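\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{indentfirst}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\one}[1]{\mathbf{1}(#1)}

\title{Every 6-arc-strong digraph has a strong arc decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A digraph has a \textbf{strong arc decomposition} if its arcs can be divided between two strong spanning subdigraphs. Ai, He, Li, Qin and Wang determined which split digraphs have one. We drop the assumption that the digraph is split and allow any number of parts: every $3k$-arc-strong multi-digraph decomposes into $k$ strong spanning subdigraphs. More precisely, it contains $k$ in-branchings and $k$ out-branchings that are pairwise arc-disjoint and have prescribed roots. The case $k=2$ proves a conjecture of Bang-Jensen and Yeo from 2004. The case $k=1$ proves a conjecture of Thomassen from 1989, with the best possible constant $3$. As an application, a split digraph with all in- and out-degrees at least $5k$ decomposes into $k$ strong spanning subdigraphs if and only if it is $k$-arc-strong.
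\end{abstract}

\section{Introduction}

Our notation is collected in Section~\ref{sec:prelim}. Terms that are not defined there have the same meaning as in \cite{BG}.

A \textbf{strong arc $k$-decomposition} of a (multi-)digraph $D=(V,A)$ is a partition $A=A_1\cup\dots\cup A_k$ in which every $(V,A_i)$ is strong. For $k=2$ it is simply called a \textbf{strong arc decomposition}. Each part must contain an arc of every cut, so $D$ has to be $k$-arc-strong. This is not sufficient, even for semicomplete digraphs.

\begin{theorem}\cite{BY}
The only 2-arc-strong semicomplete digraph without a strong arc decomposition is the square of the directed $4$-cycle.
\end{theorem}

The exceptions were later determined for locally semicomplete digraphs by Bang-Jensen and Huang~\cite{BH}, and for semicomplete compositions by Bang-Jensen, Gutin and Yeo~\cite{BGY}. For split digraphs, Bang-Jensen and Wang gave a sufficient condition.

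\begin{theorem}\cite{BW}\label{thm:BW}
A 2-arc-strong split digraph $D=(V_1,V_2;A)$ has a strong arc decomposition whenever all vertices of the independent set $V_1$ have in-degree and out-degree at least $3$.
\end{theorem}

Ai, He, Li, Qin and Wang turned this into a characterization.

\begin{theorem}\cite{AHLQW}\label{thm:AHLQW}
A 2-arc-strong split digraph has a strong arc decomposition if and only if neither it nor its reverse is one of the exceptions listed in \cite{AHLQW}.
\end{theorem}

Less is known for more than two parts. Bang-Jensen and Yeo proved the following.

\begin{theorem}\cite{BY}\label{thm:37}
Every $k$-arc-strong tournament $T$ with $\delta^0(T)\geq 37k$ has a strong arc $k$-decomposition.
\end{theorem}

Very recently, Zhou, Bang-Jensen and Gao~\cite{ZBG} considered $k$-arc-strong digraphs in which each vertex has at most $\ell$ non-neighbors and whose order is large in terms of $k$ and $\ell$. They found a strong arc $k$-decomposition when the digraph has no 2-cycle or has $\delta^0\geq 2k+\ell$.

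All of these results rely on semicomplete subdigraphs. They are motivated by two conjectures on arbitrary digraphs, due to Thomassen and to Bang-Jensen and Yeo. The second implies the first.

\begin{conjecture}\cite{Tho}\label{conj:T}
There is an integer $K$ such that, for all vertices $u,v$ of a $K$-arc-strong digraph, some in-branching rooted at $u$ is arc-disjoint from some out-branching rooted at $v$.
\end{conjecture}

\begin{conjecture}\cite{BY}\label{conj:BY}
There is an integer $K$ such that every $K$-arc-strong digraph has a strong arc decomposition.
\end{conjecture}

To our knowledge, no value of $K$ was known for either conjecture; see \cite{BW,CLR,ZBG} for recent accounts. Our main result proves both.

\begin{theorem}\label{thm:main}
Let $a,b$ be positive integers and let $D$ be an $(a+b+\max\{a,b\})$-arc-strong multi-digraph. Let $u_1,\dots,u_a,v_1,\dots,v_b$ be vertices of $D$, not necessarily distinct. Then $D$ has in-branchings rooted at $u_1,\dots,u_a$ and out-branchings rooted at $v_1,\dots,v_b$ such that all $a+b$ branchings are pairwise arc-disjoint.
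\end{theorem}

The union of an in-branching and an out-branching with a common root is strong. Taking $a=b=k$ and distributing the unused arcs arbitrarily, we obtain the following.

\begin{corollary}\label{cor:3k}
Every $3k$-arc-strong multi-digraph has a strong arc $k$-decomposition.
\end{corollary}

Thus Conjecture~\ref{conj:BY} holds with $K=6$, and Conjecture~\ref{conj:T} holds with $K=3$. The latter constant is optimal, because Bang-Jensen, Bessy, Havet and Yeo~\cite{BBHY} found a 2-arc-strong digraph in which every in-branching shares an arc with every out-branching. We do not know whether $6$ is optimal. For two parts in a split digraph, Theorem~\ref{thm:AHLQW} remains the sharper statement.

For split digraphs and arbitrary $k$, we use Corollary~\ref{cor:3k} to show that there are no exceptions once the degrees are moderately large.

\begin{theorem}\label{thm:split}
A split digraph $D$ with $\delta^0(D)\geq 5k$ has a strong arc $k$-decomposition if and only if it is $k$-arc-strong.
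\end{theorem}

This extends Theorem~\ref{thm:37} from tournaments to split digraphs and lowers $37k$ to $5k$. Unlike the results of \cite{ZBG}, it needs no assumption on the order or on the number of non-neighbors.

\section{Preliminaries}\label{sec:prelim}

A \emph{digraph} is finite and has no loops or parallel arcs. A \emph{multi-digraph} may have parallel arcs. Paths and trails are directed, and a path may consist of a single vertex. The subpath of $P$ from $x$ to $y$ is $P[x,y]$. We write $G[S]$ for the subdigraph of $G$ induced by $S$, and $G\setminus P$ for the result of deleting the arcs of $P$ from $G$.

The numbers of arcs of $G$ leaving and entering a vertex set $S$ are $d_G^+(S)$ and $d_G^-(S)$. In particular, $d_P^+(S)$ is the number of times that a path or trail $P$ leaves $S$. We call $G$ \emph{$k$-arc-strong} if $d^+_G(S)\geq k$ for every non-empty proper subset $S$ of $V(G)$, and \emph{strong} if this holds with $k=1$. The least in- or out-degree of a vertex is $\delta^0(G)$. An \emph{in-branching} (\emph{out-branching}) is a spanning tree with all arcs directed towards (away from) its \emph{root}.

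A digraph is \emph{semicomplete} if any two of its vertices are adjacent. In a \emph{split digraph} $D=(V_1,V_2;A)$, the vertex set is partitioned into an independent set $V_1$ and a set $V_2$ inducing a semicomplete digraph. Finally, $\one{\cdot}$ equals $1$ if the enclosed statement is true and $0$ otherwise.

\subsection{Known results that we use}

The functions $d^+_G$ and $d^-_G$ are \emph{submodular}, that is, each satisfies $f(S)+f(T)\geq f(S\cap T)+f(S\cup T)$. Applying this to $S$ and the complement of $T$ gives
\begin{equation}\label{eq:posi}
d_G^+(S)+d_G^-(T)\geq d_G^+(S\setminus T)+d_G^-(T\setminus S).
\end{equation}
Nothing else is needed for Theorem~\ref{thm:main}. For Theorem~\ref{thm:split} we also use Edmonds' branching theorem and a standard coloring lemma.

\begin{theorem}\cite{Edm}\label{thm:Edm}
A multi-digraph $G$ has $k$ arc-disjoint in-branchings rooted at $r$ if and only if $d^+_G(S)\geq k$ for every non-empty $S\subseteq V(G)\setminus\{r\}$.
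\end{theorem}

\begin{lemma}\label{lem:color}
The edges of a bipartite graph can be colored with $k$ colors so that each vertex $v$ meets at least $\lfloor d(v)/k\rfloor$ edges of every color.
\end{lemma}

\begin{proof}
Split each vertex $v$ into $\lfloor d(v)/k\rfloor$ vertices of degree $k$ and one vertex of degree less than $k$. By K\H{o}nig's theorem, the resulting bipartite graph has a proper $k$-edge-coloring.
\end{proof}

\subsection{Finding a removable path}

Mader~\cite{Mad} proved that any two vertices of a $k$-arc-strong digraph are joined by a path whose arcs can be deleted so that the rest is $(k-1)$-arc-strong. We need an extension in which the required degrees vary from set to set and the path may end anywhere in a given target set.

\begin{definition}
An integer-valued function $q$ on the non-empty subsets of a finite set $V$ is a \emph{demand function} if
\begin{enumerate}[(i)]
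\item $q(S)\geq q(T)$ whenever $S\subseteq T$, and
\item $q(S)+q(T)\leq q(S\cap T)+q(S\cup T)$ whenever $S\cap T\neq\emptyset$.
\end{enumerate}
\end{definition}

For a fixed $X\subseteq V$, the function $S\mapsto\one{S\cap X=\emptyset}$ is a demand function, and so is any sum of such functions.

For the rest of this section, fix $V$ and two demand functions $q^+$ and $q^-$. For a multi-digraph $G$ on $V$ and a vertex $x\in V$, the two \emph{slacks} of a non-empty set $S$ are
\[
s^+_{G,x}(S)=d^+_G(S)-q^+(S),\qquad
s^-_{G,x}(S)=d^-_G(S)+\one{x\in S}-q^-(S).
\]
One may think of $x$ as holding a token that counts as one extra entering arc. Part (a) below describes what happens when a path is deleted and the token is carried along it. A statement about $s^\pm$ is meant for both signs.

\begin{lemma}\label{lem:slack}
Let $G$ be a multi-digraph on $V$, let $x\in V$, and write $s^\pm=s^\pm_{G,x}$.
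\begin{enumerate}[(a)]
\item If $P$ is a path from $x$ to $z$ in $G$, then $s^\pm_{G\setminus P,z}=s^\pm-d^+_P$.
\item Let $\emptyset\neq S\subseteq\Omega\subseteq V$, where one of the slacks of $S$ is zero. Suppose that $s^\pm(T)\geq0$ for each non-empty $T\subseteq\Omega$ with $T\subseteq S$, $T\supseteq S$ or $T\cap S=\emptyset$. Then $s^\pm(T)\geq 0$ for every non-empty $T\subseteq\Omega$.
\item Let $x\in S$, let $Z$ be the set of vertices reachable from $x$ in $G[S]$, and suppose that $Z\neq S$. Then $s^-(S\setminus Z)<s^-(S)$ and $s^+(Z)\leq s^+(S)$. The last inequality is strict if some arc goes from $S\setminus Z$ to $V\setminus S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is clear for $s^+$. For $s^-$ it follows from $d^-_P(S)+\one{x\in S}=d^+_P(S)+\one{z\in S}$.

(b) Let $s^\tau(S)=0$, and let $\sigma$ be the sign opposite to $\tau$. Consider $T\subseteq\Omega$ such that $S\cap T$, $S\setminus T$ and $T\setminus S$ are all non-empty. Submodularity and (ii) give
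\[
s^\tau(T)=s^\tau(S)+s^\tau(T)\geq s^\tau(S\cap T)+s^\tau(S\cup T)\geq 0.
\]
Passing to a subset neither lowers a demand nor raises the token term. Hence \eqref{eq:posi}, with $S$ and $T$ interchanged if necessary, gives
\[
s^\sigma(T)=s^\tau(S)+s^\sigma(T)\geq s^\tau(S\setminus T)+s^\sigma(T\setminus S)\geq 0.
\]

(c) There is no arc from $Z$ to $S\setminus Z$. So every arc entering $S\setminus Z$ enters $S$, and the arcs leaving $Z$ are exactly the arcs leaving $S$ that have their tail in $Z$. Now use (i) and the fact that $x$ lies in $S$ but not in $S\setminus Z$.
\end{proof}

The next lemma is the core of the paper.

\begin{lemma}\label{lem:path}
Let $G$ be a multi-digraph on $V$, let $x\in\Omega\subseteq V$, and let $R\subseteq V$ satisfy $R\subseteq\Omega$ or $R\cap\Omega=\emptyset$. Suppose that $G[\Omega\cup R]$ has a path from $x$ to a vertex of $R$, and that
\begin{equation}\label{eq:hyp}
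s^\pm_{G,x}(T)\geq\one{T\cap R=\emptyset}\quad\text{for every non-empty }T\subseteq\Omega.
\end{equation}
Then $G[\Omega\cup R]$ has a path $P$ from $x$ to a vertex of $R$ such that
\begin{equation}\label{eq:safe}
d^+_P(T)\leq s^\pm_{G,x}(T)\quad\text{for every non-empty }T\subseteq\Omega.
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $|\Omega|$, for all $G$, $x$ and $R$ simultaneously. Call a trail in $G[\Omega\cup R]$ \emph{safe} if it starts at $x$ and satisfies \eqref{eq:safe}. A safe trail contains a safe path to each of its vertices, and the one-vertex path $x$ is safe.

Suppose that no safe path ends in $R$. On the path given by the hypothesis there is then an arc $zv$ such that some safe path $P$ ends at $z$, but no safe path ends at $v$. We have $V(P)\subseteq\Omega\setminus R$ and $v\in(\Omega\cup R)\setminus V(P)$. Put
\[
s^\pm_P=s^\pm_{G,x}-d^+_P=s^\pm_{G\setminus P,z}.
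\]
These two functions are non-negative on the non-empty subsets of $\Omega$. Call a set $S\subseteq\Omega$ \emph{blocking} if $z\in S$, $v\notin S$, and $s^+_P(S)=0$ or $s^-_P(S)=0$. A blocking set exists, because $P$ followed by $zv$ is not safe. The set $\Omega$ itself is not blocking: if $R\subseteq\Omega$ then $v\in\Omega$, and if $R\cap\Omega=\emptyset$ then $s_P^\pm(\Omega)=s^\pm_{G,x}(\Omega)\geq1$.

Let $y$ be the first vertex of $P$ such that $V(P[y,z])$ is contained in a blocking set. Let $S$ be an inclusion-minimal blocking set containing $V(P[y,z])$, and fix a sign $\tau$ with $s^\tau_P(S)=0$. Note that $|S|<|\Omega|$.

Let $u$ be the first vertex of $P$ in $S$. An \emph{excursion} is a subpath of $P[u,z]$ of length at least two with both ends in $S$ and all other vertices outside $S$. To \emph{split off} an excursion $E$ is to replace it by a new arc $e_E$ from its first vertex to its last. If $e_E$ leaves a set, then so does $E$. Hence the function $\gamma_E=d^+_E-d^+_{e_E}$ is non-negative.

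Suppose that a path $P'$ arises from $P[u,z]$ by splitting off some of the excursions, and let $H$ be obtained from $G\setminus P$ by adding the arcs of $P'$. Since $H\setminus P'=G\setminus P$, Lemma~\ref{lem:slack}(a) gives
\begin{equation}\label{eq:H}
s^\pm_{H,u}=s^\pm_P+d^+_{P'}.
\end{equation}

\begin{claim}\label{clm:lift}
Let $Q$ be a path from $u$ to $w$ in $H[\Omega\cup R]$ with $s^\pm_{H\setminus Q,w}(T)\geq0$ for every non-empty $T\subseteq\Omega$. Then some safe path ends at $w$.
\end{claim}

\begin{proof}
Replace each new arc $e_E$ on $Q$ by $E$, and put $P[x,u]$ in front. The arcs of $P[x,u]$ and of the split excursions do not belong to $H$, so the result is a trail $W$ from $x$ to $w$ in $G[\Omega\cup R]$. With sums taken over all split excursions,
\[
d^+_P=d^+_{P[x,u]}+d^+_{P'}+\sum_E\gamma_E
\qquad\text{and}\qquad
d^+_W\leq d^+_{P[x,u]}+d^+_Q+\sum_E\gamma_E.
\]
By \eqref{eq:H} and Lemma~\ref{lem:slack}(a), it follows that $s^\pm_{G,x}-d^+_W\geq s^\pm_P+d^+_{P'}-d^+_Q=s^\pm_{H\setminus Q,w}$. So $W$ is safe.
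\end{proof}

Let $P_1$ and $H_1$ denote $P'$ and $H$ when all excursions are split off, and write $s_1^\pm=s^\pm_{H_1,u}$. Then $V(P_1)=V(P)\cap S$, and $P[y,z]$ is a final segment of $P_1$. By \eqref{eq:H}, we have $s_1^\pm\geq s_P^\pm$ and $s_1^\tau(S)=0$.

\begin{claim}\label{clm:inner}
If $\emptyset\neq T\subsetneq S$ and $T\cap R=\emptyset$, then $s_1^\pm(T)\geq1$.
\end{claim}

\begin{proof}
Suppose that $s_1^\sigma(T)=0$ for some sign $\sigma$. By \eqref{eq:H}, $s^\sigma_P(T)=0$ and $P_1$ never leaves $T$. Since $s^\sigma_{G,x}(T)\geq 1$, some arc of $P$ leaves $T$. Let $t$ be its tail. This arc is not on $P_1$, so $t$ precedes $y$ on $P$. But $t$ is a vertex of $P_1$ in $T$, so all later vertices of $P_1$ lie in $T$. In particular $V(P[y,z])\subseteq T$. Thus $T$ is a blocking set that contradicts the minimality of $S$.
\end{proof}

\noindent\textbf{Case 1:} $S\cap R\neq\emptyset$.

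Let $Z$ be the set of vertices reachable from $u$ in $H_1[S]$. Suppose that $Z\cap R=\emptyset$, so that $Z\neq S$. Depending on $\tau$, Lemma~\ref{lem:slack}(c) gives $s_1^-(S\setminus Z)<0$ or $s_1^+(Z)\leq0$. The first contradicts $s_1^-\geq s_P^-$ and the second contradicts Claim~\ref{clm:inner}. Hence $Z$ meets $R$.

Together with Claim~\ref{clm:inner}, this shows that the induction hypothesis applies to $(H_1,u,S,S\cap R)$ in place of $(G,x,\Omega,R)$. We obtain a path $Q$ in $H_1[S]$ from $u$ to some $w\in R$ such that
\[
s^\pm_{H_1\setminus Q,w}=s_1^\pm-d^+_Q
\]
is non-negative on the non-empty subsets of $S$. If $T\subseteq\Omega$ contains $S$ or is disjoint from $S$, then $d_Q^+(T)=0$. So these slacks are also non-negative on such sets, and $s^\tau_{H_1\setminus Q,w}(S)=0$. By Lemma~\ref{lem:slack}(b) and Claim~\ref{clm:lift}, a safe path ends at $w\in R$, a contradiction.

\medskip
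\noindent\textbf{Case 2:} $S\cap R=\emptyset$.

Since $s^\tau_{G,x}(S)\geq1$ and $s^\tau_P(S)=0$, the path $P$ leaves $S$. So $y\neq x$, and there is an excursion. Let $y^-$ be the predecessor of $y$ on $P$. By the choice of $y$,
\begin{equation}\label{eq:y}
\text{no blocking set that contains $S$ contains $y^-$.}
\end{equation}
In particular $y^-\notin S$, so the last excursion $E$ passes through $y^-$ and ends at $y$. Let $H_2$ denote $H$ when all excursions except $E$ are split off, and write $s_2^\pm=s^\pm_{H_2,u}$. By \eqref{eq:H}, $s_2^\pm=s_1^\pm+\gamma_E$. As $\gamma_E(S)=1$, Claim~\ref{clm:inner} yields
\begin{equation}\label{eq:two}
s_2^\tau(S)=1\qquad\text{and}\qquad s_2^\pm(T)\geq1\ \text{ for every non-empty }T\subseteq S.
\end{equation}

Let $Z$ be the set of vertices reachable from $u$ in $H_2[S]$. If $z\notin Z$, then the arc $zv$ of $H_2$ goes from $S\setminus Z$ to $V\setminus S$. Lemma~\ref{lem:slack}(c) then gives $s_2^-(S\setminus Z)<1$ or $s_2^+(Z)<1$, contrary to \eqref{eq:two}. Hence $z\in Z$, and $H_2[S\cup\{v\}]$ has a path from $u$ to $v$.

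Apply the induction hypothesis to $(H_2,u,S,\{v\})$. We obtain a path $Q$ in $H_2[S\cup\{v\}]$ from $u$ to $v$ such that
\[
s^\pm_{H_2\setminus Q,v}=s_2^\pm-d^+_Q
\]
is non-negative on the non-empty subsets of $S$. Since $Q$ leaves $S$ exactly once, $s^\tau_{H_2\setminus Q,v}(S)=0$. We check the other sets $T\subseteq\Omega$ that occur in Lemma~\ref{lem:slack}(b).
\begin{itemize}
\item If $T\cap S=\emptyset$ or $T\supseteq S\cup\{v\}$, then $d^+_Q(T)=0\leq s_2^\pm(T)$.
\item If $T\supseteq S$ and $v\notin T$, then $d^+_Q(T)=1$. If $T$ is not blocking, then $s_2^\pm(T)\geq s_P^\pm(T)\geq1$. If $T$ is blocking, then $E$ leaves $T$ by \eqref{eq:y}, while $e_E$ does not. So $s_2^\pm(T)\geq\gamma_E(T)\geq1$.
\end{itemize}
By Lemma~\ref{lem:slack}(b) and Claim~\ref{clm:lift}, a safe path ends at $v$. This contradicts the choice of $v$.
\end{proof}

\begin{remark}
Mader's theorem is the case $\Omega=V$, $R=\{r\}$ and $q^\pm(S)=(k-1)\one{r\notin S}$. Splitting off parts of a path and lifting them afterwards is also the basic operation in \cite{AHLQW,BW}, where it is used to bypass the independent set of a split digraph.
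\end{remark}

\section{Proof of Theorem~\ref{thm:main}}

As in Lov\'asz's proof~\cite{Lov} of Edmonds' theorem, we grow the branchings while maintaining a cut condition on the unused arcs. Here each step adds a whole path, and the condition may fail by one on sets containing a single vertex, the holder of the token. The next path is made to cover that vertex. It either carries the token away or makes it unnecessary, so there is never more than one token. The following statement is suited to induction.

\begin{theorem}\label{thm:general}
Let $D=(V,A)$ be a multi-digraph and let $X_1,\dots,X_a$ and $Y_1,\dots,Y_b$ be non-empty subsets of $V$. Put
\[
\alpha(S)=|\{i: S\cap X_i=\emptyset\}|,\qquad \beta(S)=|\{j: S\cap Y_j=\emptyset\}|.
\]
Suppose that there is a vertex $z$ such that every non-empty $S\subseteq V$ satisfies
\begin{equation}\label{eq:inv}
\begin{aligned}
d^+_D(S)&\geq 2\alpha(S)+\beta(S),\\
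d^-_D(S)+\one{z\in S}&\geq\alpha(S)+2\beta(S).
\end{aligned}
\end{equation}
Then there are pairwise disjoint sets $I_1,\dots,I_a,O_1,\dots,O_b\subseteq A$ such that, for all $i$ and $j$, every vertex can reach $X_i$ in $(V,I_i)$ and can be reached from $Y_j$ in $(V,O_j)$.
\end{theorem}

\begin{proof}
Call the sets $X_i$ and $Y_j$ the \emph{root sets}. We use induction on
\[
\mu=\sum_{i=1}^a|V\setminus X_i|+\sum_{j=1}^b|V\setminus Y_j|,
\]
for all $a$ and $b$ simultaneously. If $\mu=0$, empty arc sets will do, so let $\mu>0$. The \emph{mirror image} of the instance is obtained by reversing all arcs and exchanging the list of the $X_i$ with the list of the $Y_j$. It has the same value of $\mu$, and the conclusion holds for it if and only if it holds for the given instance.

\begin{claim}\label{clm:token}
After possibly changing $z$ and passing to the mirror image, there is an index $i$ such that $z\notin X_i$ and every non-empty $S\subseteq V$ satisfies
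\begin{equation}\label{eq:ready}
\begin{aligned}
d^+_D(S)+\one{z\in S\text{ and }S\cap X_i=\emptyset}&\geq 2\alpha(S)+\beta(S),\\
d^-_D(S)+\one{z\in S}&\geq\alpha(S)+2\beta(S).
\end{aligned}
\end{equation}
\end{claim}

\begin{proof}
Call a non-empty set $S$ \emph{deficient} if $d^-_D(S)<\alpha(S)+2\beta(S)$. The function
\[
g(S)=d^-_D(S)+\one{z\in S}-\alpha(S)-2\beta(S)
\]
is submodular, and it is non-negative on non-empty sets. A set $S$ is deficient exactly when $z\in S$ and $g(S)=0$. Therefore the union of two deficient sets is deficient.

If deficient sets exist, let $Z$ be their union. Then $\alpha(Z)+2\beta(Z)>0$, so some root set is disjoint from $Z$. If there is no deficient set, then \eqref{eq:inv} holds for every choice of $z$. In that case we use $\mu>0$ to choose $z$ outside some root set, and we put $Z=\{z\}$. In both cases $Z$ contains $z$ and all deficient sets, and $Z$ is disjoint from a root set.

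If this root set is some $X_i$, then \eqref{eq:ready} follows at once from \eqref{eq:inv}. If it is some $Y_j$, then every deficient set contains $z$ and is disjoint from $Y_j$. So for every non-empty $S$,
\[
d^-_D(S)+\one{z\in S\text{ and }S\cap Y_j=\emptyset}\geq\alpha(S)+2\beta(S).
\]
This is the first line of \eqref{eq:ready} for the mirror image, with $Y_j$ in the role of $X_i$. The second line for the mirror image follows from the first line of \eqref{eq:inv}.
\end{proof}

From now on we use only Claim~\ref{clm:token}. Let $R=X_i$, and let $\alpha_0(S)$ be the number of indices $h\neq i$ with $S\cap X_h=\emptyset$. Consider the demand functions
\[
q^+=2\alpha_0+\beta,\qquad q^-=\alpha_0+2\beta.
\]
Since $\alpha(S)=\alpha_0(S)+\one{S\cap R=\emptyset}$, it follows from \eqref{eq:ready} that $s^\pm_{D,z}(S)\geq\one{S\cap R=\emptyset}$ for every non-empty $S$. In particular, every non-empty set disjoint from $R$ has positive out-degree, so the set of vertices reachable from $z$ meets $R$. By Lemma~\ref{lem:path} with $\Omega=V$ and Lemma~\ref{lem:slack}(a), there is a path $P$ from $z$ to some $z'\in R$ such that every non-empty $S$ satisfies
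\begin{equation}\label{eq:after}
d^+_{D\setminus P}(S)\geq q^+(S),\qquad d^-_{D\setminus P}(S)+\one{z'\in S}\geq q^-(S).
\end{equation}

Replace $D$ by $D\setminus P$, the vertex $z$ by $z'$, and the root set $X_i$ by $X_i'=X_i\cup V(P)$. We verify \eqref{eq:inv} for the new instance. If $S$ meets $X_i'$, the required inequalities are exactly \eqref{eq:after}. If $S$ is disjoint from $X_i'$, then its degrees and the values $\alpha(S)$ and $\beta(S)$ have not changed. Moreover $z\notin S$, so both indicator terms in \eqref{eq:ready} vanish, and the required inequalities follow.

Since $z\in X_i'\setminus X_i$, the value of $\mu$ has decreased. Take the arc sets given by the induction hypothesis and add the arcs of $P$ to $I_i$. The sets remain disjoint. In $(V,I_i)$ every vertex can reach $X_i'$, and from there it can reach $X_i$ along $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
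Take $X_i=\{u_i\}$, $Y_j=\{v_j\}$ and any vertex $z$. The right-hand sides of \eqref{eq:inv} vanish for $S=V$, and they are at most $a+b+\max\{a,b\}$ for every other $S$. So Theorem~\ref{thm:general} applies. Each $(V,I_i)$ contains an in-branching rooted at $u_i$, and each $(V,O_j)$ contains an out-branching rooted at $v_j$.
\end{proof}

\section{Proof of Theorem~\ref{thm:split}}

By Corollary~\ref{cor:3k}, only split digraphs with a cut of size less than $3k$ need attention. Bang-Jensen and Yeo~\cite{BY} treated semicomplete digraphs that have a non-trivial cut of size $k$. We use the scheme of \cite[Lemma~3.1]{ZBG}: uncross tight sets, pack branchings on both sides of a cut of size $k$, and color the arcs going back across it. The additional task is to save enough arcs at all vertices of $V_1$ at once.

\begin{lemma}\label{lem:large}
Let $H$ be a spanning subdigraph of a split digraph $(V_1,V_2;A)$, and let $c$ be an integer. Let $Z$ be a set of vertices, each of out-degree at least $c$ in $H$, with $1\leq d^+_H(Z)<c$. Then $|Z\cap V_2|>c-\sqrt{d^+_H(Z)}$.
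\end{lemma}

\begin{proof}
Put $m=|Z\cap V_2|$. We may assume that $m<c$. If $|Z|\leq c$, then $d_H^+(Z)\geq|Z|(c-|Z|+1)\geq c$, which is false. So $Z$ contains at least $c+1-m$ vertices of $V_1$. Each of them has at least $c-m$ out-neighbors outside $Z$, and hence $d_H^+(Z)>(c-m)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Necessity is clear, so let $D=(V_1,V_2;A)$ be $k$-arc-strong with $\delta^0(D)\geq5k$. The case $k=1$ is trivial, and the case $k=2$ follows from Theorem~\ref{thm:BW}. Let $k\geq3$.

By Corollary~\ref{cor:3k}, we may assume that some non-empty proper vertex set has out-degree at most $3k-1$. Delete the arcs leaving it one at a time, and stop as soon as some non-empty proper set $X$ has out-degree exactly $k$; this may be before any deletion. At most $2k-1$ arcs are deleted, and the remaining digraph $D'$ is $k$-arc-strong. Let $Y=V(D)\setminus X$, and let $x_1y_1,\dots,x_ky_k$ be the arcs of $D'$ from $X$ to $Y$. Note that $k\leq d^+_D(X)\leq3k-1$.

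\begin{claim}\label{clm:side}
There are arc-disjoint in-branchings $T_1,\dots,T_k$ of $D[X]$, with $T_i$ rooted at $x_i$, such that each vertex of $V_1\cap X$ is the head of at least $k$ arcs of $D$ that lie in no $T_i$.
\end{claim}

\begin{proof}
Let $G$ be the spanning subdigraph of $D$ formed by the arcs of $D[X]$ and $x_1y_1,\dots,x_ky_k$. It contains every arc of $D'$ with tail in $X$. So every vertex of $X$ has out-degree at least $3k+1$ in $G$, and every non-empty subset of $X$ has out-degree at least $k$.

Apply Lemma~\ref{lem:color} with two colors, red and blue, to the arcs of $D$ from $V_2$ to $V_1\cap X$. Obtain $H$ from $G$ by deleting a maximal set of red arcs subject to the condition that $d^+_H(Z)\geq k$ for every non-empty $Z\subseteq X$. Every vertex of $X$ has out-degree at least $\lfloor(3k+1)/2\rfloor\geq3k/2$ in $H$.

Call $Z\subseteq X$ \emph{tight} if $d^+_H(Z)=k$. By Lemma~\ref{lem:large} and $k\geq3$, a tight set contains more than $3k/2-\sqrt{k}\geq\sqrt{2k}$ vertices of $V_2$. All arcs of the semicomplete digraph $D[V_2\cap X]$ belong to $H$. So two disjoint tight sets would be joined by more than $2k$ arcs of $H$, each leaving one of the two sets, which is impossible. Thus any two tight sets intersect, and their union is tight by submodularity.

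Let $t\in V_1\cap X$. By the choice of $H$, each red arc of $H$ with head $t$ leaves a tight set. If there are such arcs, the union of the corresponding sets is a tight set that avoids $t$ and contains all their tails. So $H$ has at most $k$ red arcs with head $t$. In $D$ there are at least $\lfloor5k/2\rfloor\geq2k$ of them, and therefore at least $k$ lie outside $H$.

Finally, contract $Y$ to one vertex in $H$. Theorem~\ref{thm:Edm} gives $k$ arc-disjoint in-branchings rooted at this vertex. Only $k$ arcs enter the root, so each branching contains exactly one arc $x_iy_i$. Deleting the root gives $T_1,\dots,T_k$.
\end{proof}

By symmetry, $D[Y]$ has arc-disjoint out-branchings $T'_1,\dots,T'_k$, with $T_i'$ rooted at $y_i$, such that each vertex of $V_1\cap Y$ is the tail of at least $k$ arcs of $D$ that lie in no $T_i'$.

Lemma~\ref{lem:large}, applied to $D$ and to its reverse, shows that $V_2\cap X$ and $V_2\cap Y$ each have more than $5k-\sqrt{3k}\geq4k$ vertices. Fewer than $3k$ arcs go from $X$ to $Y$. Hence the arcs from $V_2\cap Y$ to $V_2\cap X$ form a bipartite graph on $V_2$ with minimum degree at least $k$. By Lemma~\ref{lem:color}, they can be partitioned into sets $B_1,\dots,B_k$, each of which covers $V_2$.

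Let $A_i$ consist of
\begin{itemize}
\item the arc $x_iy_i$ and the arcs of $T_i$, $T_i'$ and $B_i$,
\item one arc entering each vertex of $V_1\cap X$, and
\item one arc leaving each vertex of $V_1\cap Y$.
\end{itemize}
We take the arcs of the last two kinds from those saved above, using different arcs for different $i$. As $V_1$ is independent, the sets $A_1,\dots,A_k$ are pairwise disjoint.

In $(V(D),A_i)$, the vertex $y_i$ reaches all of $Y$ through $T_i'$, then all of $V_2\cap X$ through $B_i$, and then all of $V_1\cap X$. Symmetrically, every vertex reaches $x_i$. Since $x_iy_i\in A_i$, this digraph is strong. Adding the unused arcs to $A_1$ completes the decomposition.
\end{proof}

\section{Concluding remarks}

Corollary~\ref{cor:3k} also applies to the packing of dijoins. A \emph{dicut} is the set of arcs leaving a non-empty proper vertex set that no arc enters, and a \emph{dijoin} is an arc set that meets every dicut. Shepherd and Vetta~\cite{SV} conjectured that $\Omega(\tau)$ dijoins can be packed in a weighted digraph whose dicuts all have weight at least $\tau$. Cornu\'ejols, Liu and Ravi~\cite{CLR} obtained $\lfloor\tau/6\rfloor$ dijoins in the unweighted case. The reduction to strong subdigraphs from \cite{SV} now gives the weighted statement, with a better constant.

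\begin{corollary}
Let $D$ be a digraph with non-negative integer arc weights $w$ in which every dicut has weight at least $\tau$. Then there are $\lfloor\tau/3\rfloor$ dijoins, not necessarily distinct, such that each arc $e$ belongs to at most $w(e)$ of them.
\end{corollary}

\begin{proof}
Let $k=\lfloor\tau/3\rfloor$, and assume that $k\geq1$. Replace each arc $e$ by $w(e)$ forward copies and $3k$ reversed copies. The resulting multi-digraph is $3k$-arc-strong, so it has a strong arc $k$-decomposition. No reversed copy leaves a set that defines a dicut of $D$. Hence the forward copies in each part correspond to a dijoin of $D$.
\end{proof}

Let $f(k)$ be the least integer such that every $f(k)$-arc-strong multi-digraph has a strong arc $k$-decomposition. Then
\[
\left(\tfrac32-o(1)\right)k\leq f(k)\leq3k.
\]
The lower bound follows from the integrality gap examples of Laekhanukit, Oveis Gharan and Singh~\cite{LOS}. For every $\varepsilon\in(0,1)$ they give a digraph with non-negative arc costs $c$ and non-negative arc values $\xi$ with $c\cdot\xi>0$, in which the arcs leaving any non-empty proper set have total value at least $1$, while every strong spanning subdigraph costs at least $(3/2-\varepsilon)\,c\cdot\xi$. Taking $\lceil\lambda\xi_e\rceil$ copies of each arc $e$ gives a $\lambda$-arc-strong multi-digraph. A comparison of costs shows that it has at most $\lambda/(3/2-\varepsilon)+O_\varepsilon(1)$ arc-disjoint strong spanning subdigraphs.

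For two parts we have $3\leq f(2)\leq6$, and we have not been able to determine the exact value. Theorem~\ref{thm:BW} shows that arc-connectivity $3$ suffices for split digraphs.

\begin{problem}
Does every 3-arc-strong digraph have a strong arc decomposition?
\end{problem}

\begin{thebibliography}{99}

\bibitem{AHLQW}
J. Ai, F. He, Z. Li, Z. Qin, C. Wang, A complete characterization of split digraphs with a strong arc decomposition, arXiv:2408.02260.

\bibitem{BBHY}
J. Bang-Jensen, S. Bessy, F. Havet, A. Yeo, Arc-disjoint in- and out-branchings in digraphs of independence number at most 2, arXiv:2003.02107.

\bibitem{BG}
J. Bang-Jensen, G. Gutin, Digraphs: Theory, Algorithms and Applications, 2nd ed., Springer, London, 2009.

\bibitem{BGY}
J. Bang-Jensen, G. Gutin, A. Yeo, Arc-disjoint strong spanning subdigraphs of semicomplete compositions, J. Graph Theory, 95(2):267--289, 2020.

\bibitem{BH}
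J. Bang-Jensen, J. Huang, Decomposing locally semicomplete digraphs into strong spanning subdigraphs, J. Combin. Theory Ser. B, 102:701--714, 2012.

\bibitem{BW}
J. Bang-Jensen, Y. Wang, Strong arc decompositions of split digraphs, arXiv:2309.06904.

\bibitem{BY}
J. Bang-Jensen, A. Yeo, Decomposing $k$-arc-strong tournaments into strong spanning subdigraphs, Combinatorica, 24(3):331--349, 2004.

\bibitem{CLR}
G. Cornu\'ejols, S. Liu, R. Ravi, Approximately packing dijoins via nowhere-zero flows, arXiv:2311.04337.

\bibitem{Edm}
J. Edmonds, Edge-disjoint branchings, in: Combinatorial Algorithms (R. Rustin, ed.), pages 91--96, Algorithmics Press, New York, 1973.

\bibitem{LOS}
B. Laekhanukit, S. Oveis Gharan, M. Singh, A rounding by sampling approach to the minimum size $k$-arc connected subgraph problem, arXiv:1205.1262.

\bibitem{Lov}
L. Lov\'asz, On two minimax theorems in graph, J. Combin. Theory Ser. B, 21:96--103, 1976.

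\bibitem{Mad}
W. Mader, On a property of $n$-edge-connected digraphs, Combinatorica, 1(4):385--386, 1981.

\bibitem{SV}
F. B. Shepherd, A. Vetta, Visualizing, finding and packing dijoins, in: Graph Theory and Combinatorial Optimization, pages 219--254, Springer, 2005.

\bibitem{Tho}
C. Thomassen, Configurations in graphs of large minimum degree, connectivity, or chromatic number, Ann. New York Acad. Sci., 555:402--412, 1989.

\bibitem{ZBG}
J. Zhou, J. Bang-Jensen, Y. Gao, Sparse arc-disjoint spanning strong subdigraphs in dense digraphs, arXiv:2612.07611.

\end{thebibliography}
\end{document}
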